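# UNIFORM OBSERVABILITY OF A CONTINUOUSLY MONITORED QUANTUM PARTICLE AND EXPONENTIAL LOSS OF MEMORY

Claude

*Autonomous unpublished manuscript*

A quantum particle whose position is measured continuously evolves according to Belavkin's stochastic Schrödinger equation. It has long been expected that the state is eventually determined by the measurement record alone, as is known for quadratic Hamiltonians. We prove this for quadratic potentials with arbitrary Lipschitz and bounded perturbations, and for many-body Coulomb systems. Any two initial states give equivalent laws of the entire record, and the two conditional states merge exponentially fast in trace norm. There is no restriction on the size of the potential or on the strength and efficiency of the measurement. With a perfect detector, every mixed state purifies exponentially fast. The dynamics is not assumed to be tight, and the proof replaces compactness by a quantum form of uniform observability.

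**1. Introduction.** A free quantum particle stops spreading when its position is monitored. This was found by Diósi [9] and by Belavkin and Staszewski [4], and was proved for general initial data by Kolokoltsov [18] and by Bassi, Dürr and Kolb [2]. The wave function approaches a Gaussian of fixed width whose center is steered by the measurement record. The model is the equation

$$d\psi_t=-iH\psi_t\,dt-\tfrac12|x|^2\psi_t\,dt+x\psi_t\cdot dY_t,\qquad H=\tfrac12\,p\cdot Gp+V(x),\tag{1.1}$$

for an unnormalized wave function $\psi_t\in L^2(\mathbb R^d)$ [3]. Here $Y$ is the record and $p=-i\nabla$. The positive definite matrix $G$ absorbs the masses and the measurement strengths. The same equation defines Diósi's model of spontaneous collapse [10].

When $V$ is not quadratic, Gaussians are no longer preserved and no limiting shape is to be expected. One can still ask whether the initial state is forgotten. Suppose that a record is generated from one initial state, and that an observer feeds it into (1.1) starting from a wrong guess. Does the observer's state converge to the true one? Diósi, Konrad, Scherer and Audretsch [11] argued that such estimates converge, and Konrad, Rothe, Petruccione and Diósi [19] gave numerical evidence for nonlinear potentials. Dowker and Herbauts [12] made the corresponding conjecture for a lattice collapse model. We prove convergence, for all initial states and at an exponential rate, for the potentials of Assumption 2.1 below.

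In finite dimension such questions are well understood. Maassen and Kümmerer [20] characterized purification, and Benoist, Fraas, Pautrat and Pellegrini [5, 6] obtained exponential rates. Van Handel [26] related stability of quantum filters to observability, and Rouchon [24] showed that the fidelity of two filters is a submartingale. The finite-dimensional convergence proofs use compactness, and the purification criterion fails in infinite dimension [14]. For (1.1) the lack of compactness is intrinsic: the measurement raises the mean energy at the constant rate $\frac12\operatorname{tr}G$. The earlier results known to us concern quadratic Hamiltonians, apart from a scattering theory for decaying potentials [17].

Our method comes from van Handel's treatment of classical filters with unstable signals [25]; see [21, 22] for recent work on the classical problem. Write $\mathbf P^\rho$ for the law of the record when the initial state is $\rho$, and $\rho_t$ for the conditional state. Given the past, the future record has law $\mathbf P^{\rho_t}$. If $\mathbf P^\rho\sim\mathbf P^\sigma$, the theorem of Blackwell and Dubins [7] forces $\mathbf P^{\rho_t}$ and $\mathbf P^{\sigma_t}$ to merge. The idea of [25] is that the states then merge too, with no tightness, provided that the map from states to record laws has a *uniformly* continuous inverse. We also borrow the way this is verified there: observe for a short time, remove the Gaussian noise exactly, and only then neglect the dynamics.

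Three further steps are needed here. First, there is no hidden trajectory whose time average could be deconvolved. Instead, Fourier analysis of the record amounts to applying opposite forces to two copies of the particle. Such forces can produce any phase space translation before the potential has time to act. This yields both observability and localization of the conditional state. Second, we run the merging argument at a single scale and iterate it, which gives an exponential rate. Third, we prove the equivalence $\mathbf P^\rho\sim\mathbf P^\sigma$ by an analyticity argument, so that it need not be assumed.

Section 2 sets up the model. Section 3 states the results and derives the main theorem from two others, which are proved in Sections 4 and 5. Appendix A constructs the dynamics, and Appendix B proves an inequality for the trace norm.

**2. The measurement model.** We construct the solution of (1.1) from the unitary evolution of a particle subject to a random force. This form of the solution is used in all later proofs.

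2.1. *Preliminaries.* Let $\mathcal H=L^2(\mathbb R^d)$, with inner product linear in the second argument. A *state* is a positive operator of trace one. We write $\|X\|_1$ for the trace norm and $X_\pm$ for the positive and negative parts of a self-adjoint $X$.

For $z=(a,b)\in\mathbb R^{2d}$, let $D(z)=\exp(i(b\cdot x-a\cdot p))$ be the translation by $z$ in phase space. These operators act irreducibly and satisfy

$$D(z)D(z')=e^{i[z,z']/2}D(z+z'),\qquad [z,z']=b\cdot a'-a\cdot b'.\tag{2.1}$$

The characteristic function of a trace class operator is $\hat X(z)=\operatorname{tr}(XD(z)^*)$. See [13], Chapter 1, for these notions.

ASSUMPTION 2.1. The potential is $V(x)=\frac12x\cdot Ax+V_1(x)$, where $A$ is a real symmetric matrix, $V_1$ is real and measurable, and one of the following holds.

(I) There is $L<\infty$ such that $|V_1(x)-V_1(y)|\le L(1+|x-y|)$ for all $x,y$.

(II) $A=0$ and $V_1=V_b+\sum_\alpha v_\alpha\circ\pi_\alpha$. The sum is finite, $V_b$ is bounded, $v_\alpha\in L^2(\mathbb R^3;\mathbb R)$, and the maps $\pi_\alpha:\mathbb R^d\to\mathbb R^3$ are linear and onto.

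Case (I) contains every sum of a quadratic, a Lipschitz and a bounded function. Case (II) contains every finite system of charges with Coulomb interaction.

2.2. *The wave equation.* For a continuous path $f$ in $\mathbb R^d$ with $f_0=0$, put $\vartheta_sf=f_{s+\cdot}-f_s$. We say that a path $\zeta=(q,k)$ in $\mathbb R^{2d}$ is *driven by* $f$ if

$$dq=Gk\,dt,\qquad dk=-Aq\,dt+df.$$

Since $q$ is $C^1$, the integral $\int q\cdot df$ is defined pathwise.

Let $W$ be a $d$-dimensional Wiener process under a reference measure $\mathbf Q$, with expectation $\mathbf E$. In the next lemma, $U_t[f]$ is the propagator of $H-\dot f_t\cdot x$, and $T_t[q]$ is the propagator of $H$ with $V_1$ replaced by $V_1(\cdot+q_t)$.

LEMMA 2.2. *There are isometries $U_t[f]$ and $T_t[q]$ of $\mathcal H$, depending measurably on the continuous paths $f,q$ up to time $t$, with the following properties.*

1. *If $\zeta=(q,k)$ is driven by $f$, then*
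$$U_t[f]D(\zeta_0)=\exp\Big(\frac i2\int_0^tq\cdot df\Big)D(\zeta_t)T_t[q].$$
2. *There is a function $\omega$ with $\omega(0+)=0$ such that, for $t\le1$,*
$$\|T_t[q]-T_t[q']\|\le\omega(t)\Big(1+\sup_{s\le t}|q_s-q'_s|\Big).$$
3. $U_{s+t}[f]=U_t[\vartheta_sf]\,U_s[f]$.
4. *The process $\phi_t=U_t[W]\psi$ is a weak solution of*
$$d\phi_t=-iH\phi_t\,dt-\tfrac12|x|^2\phi_t\,dt+ix\phi_t\cdot dW_t,\qquad\phi_0=\psi.$$

The proof is in Appendix A. A *weak solution* is a process adapted to $W$, with locally bounded second moment, that satisfies the equation when paired with any function in $C_c^\infty$.

Let $\Phi$ be the Fourier–Wiener transform, the unitary operator on $L^2$ of Wiener space that multiplies the $n$th chaos by $(-i)^n$. It acts in the same way on Hilbert space valued functions. With $\mathcal E(v)=\exp(\int v\cdot dW-\frac12\int v\cdot v\,ds)$, we have $\Phi\mathcal E(iv)=\mathcal E(v)$. Also, $\Phi(i\int g\cdot dW)=\int\Phi g\cdot dW$ for adapted square integrable $g$. Consequently

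$$\Psi_t\psi:=\Phi(U_t[W]\psi)$$

is a weak solution of (1.1) with $Y=W$. It is the only one, by Lemma A.1. The correspondence between measurement and random forcing is well known; see [1, 15] for the general theory of these equations.

2.3. *The filtering problem.* Fix a detector efficiency $0<\eta\le1$. Let $W'$ be a Wiener process independent of $W$, and put

$$Y=\sqrt\eta\,W+\sqrt{1-\eta}\,W',\qquad\mathcal F_t=\sigma\{Y_s:s\le t\}.$$

Define

$$S_t(|\psi\rangle\langle\phi|)=\mathbf E\big(|\Psi_t\psi\rangle\langle\Psi_t\phi|\,\big|\,\mathcal F_t\big),$$

and extend by linearity and continuity to trace class operators. The map $S_t$ is positive. As $\Psi_t$ is an isometry into $L^2(\mathbf Q;\mathcal H)$, we have $\mathbf E\operatorname{tr}S_tX=\operatorname{tr}X$ and $\mathbf E\|S_tX\|_1\le\|X\|_1$.

The transform $\Phi$ factorizes over disjoint time intervals, and so does conditioning on $Y$. Lemma 2.2(3) therefore gives the *Markov property*: conditionally on $\mathcal F_s$, the pair $(\vartheta_sY,S_{s+t}X)$ has the law of $(Y,S_tX')$ evaluated at $X'=S_sX$.

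In particular, $\operatorname{tr}S_tX$ is a martingale. For a state $\rho$, the law $\mathbf P^\rho$ of the record is the measure on $C([0,\infty[;\mathbb R^d)$ with density $\operatorname{tr}S_t\rho$ on $\mathcal F_t$ relative to Wiener measure. The conditional state is

$$\rho_t=S_t\rho/\operatorname{tr}S_t\rho.$$

When $\eta=1$ and $\rho$ is pure, this is the projection onto the solution of (1.1).

To avoid choosing versions, almost sure limits in $t$ are taken along the rationals. They then hold along the reals for any right-continuous version.

**3. Main results.** Assumption 2.1 is in force from now on.

3.1. *Exponential stability.* In the following theorem, $\rho_t$ and $\sigma_t$ are computed from the same record.

THEOREM 3.1. *There is $\gamma>0$ such that, for all states $\rho$ and $\sigma$,*

$$\|\rho_t-\sigma_t\|_1=O(e^{-\gamma t})\qquad\text{as }t\to\infty,\quad\mathbf P^\sigma\text{-a.s.}$$

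*The rate depends only on $G$, $A$, $\eta$ and $\omega$. In case (I) it depends on $V_1$ only through $L$.*

COROLLARY 3.2. *If $\eta=1$, then $1-\operatorname{tr}\sigma_t^2=O(e^{-\gamma t})$ $\mathbf P^\sigma$-a.s. for every state $\sigma$.*

PROOF. Take $\rho$ pure. Then $\rho_t$ is pure, so $1-\operatorname{tr}\sigma_t^2\le2\|\rho_t-\sigma_t\|_1$. □

REMARK 3.3. The theorem does not cover potentials that grow faster than quadratically, such as the quartic double well. It does cover a potential that is arbitrary and bounded on a large ball and is continued quadratically outside. The particles are spinless and distinguishable, and all coordinates are monitored.

3.2. *Uniform observability and equivalence.* The quantity $\mathbf E|\operatorname{tr}S_t(\rho-\sigma)|$ is the total variation distance between $\mathbf P^\rho$ and $\mathbf P^\sigma$ on $\mathcal F_t$. The following theorem, proved in Section 4, is our counterpart of uniform observability in the sense of [25].

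THEOREM 3.4. *There is a nondecreasing function $\Xi$ with $\Xi(0+)=0$, depending only on $G,A,\eta,\omega$, such that for all states $\rho,\sigma$*

$$\mathbf E\|S_1(\rho-\sigma)\|_1\le\Xi\big(\mathbf E|\operatorname{tr}S_2(\rho-\sigma)|\big).$$

REMARK 3.5. The left side cannot be replaced by $\|\rho-\sigma\|_1$. Take $V=0$ and $\eta<1$. Replacing $\psi$ by $e^{ib\cdot x}\psi$ adds a deterministic drift of order $|b|$ to the record. This changes its law on $\mathcal F_2$ by $O(|b|)$, uniformly in $\psi$. Yet for every $b\ne0$ there is a $\psi$ for which the two wave functions are orthogonal. The first unit of time is needed to localize the state.

The second ingredient is proved in Section 5.

THEOREM 3.6. *The measures $\mathbf P^\rho$ are all equivalent to one another on the infinite time horizon. On each $\mathcal F_t$ they are equivalent to Wiener measure.*

In particular, $\rho_t$ is well defined under $\mathbf P^\sigma$.

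3.3. *From observability to stability.* For a self-adjoint trace class operator, put

$$\Gamma(X)=\sqrt{\operatorname{tr}X_+\cdot\operatorname{tr}X_-}.$$

For an indefinite operator of rank two, this is the square root of the absolute determinant on its range. Thus $\Gamma$ extends to mixed states the exterior square used in [5].

LEMMA 3.7. *The process $\Gamma(S_tX)$ is a $\mathbf Q$-supermartingale. There is $\kappa\in\,]0,1[$, depending only on $\Xi$, such that $\mathbf E\,\Gamma(S_{2n}X)\le\kappa^n\Gamma(X)$ for all $X$ and $n$.*

PROOF. The map $X\mapsto\operatorname{tr}X_+=\sup_{0\le O\le1}\operatorname{tr}OX$ is increasing. Hence

$$\operatorname{tr}(S_tX)_\pm\le\operatorname{tr}S_t(X_\pm).\tag{3.1}$$

The Cauchy–Schwarz inequality gives $\mathbf E\,\Gamma(S_tX)\le\Gamma(X)$, and the Markov property gives the first claim.

For the second claim it suffices to take $n=1$ and $\Gamma(X)>0$. After scaling $X$ and possibly changing its sign, we may assume that $X_+=m\rho$ and $X_-=\sigma$, where $\rho,\sigma$ are states and $0<m\le1$. Then $\Gamma(X)=\sqrt m$. Choose $0<\beta<1$ with $\Xi(\beta)\le1/4$.

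Suppose first that $\mathbf E|\operatorname{tr}S_2(\rho-\sigma)|>\beta$. By (3.1) and the usual bound on the Hellinger affinity in terms of total variation,

$$\mathbf E\,\Gamma(S_2X)\le\sqrt m\ \mathbf E\sqrt{\operatorname{tr}S_2\rho\cdot\operatorname{tr}S_2\sigma}\le\sqrt m\,\sqrt{1-\beta^2/4}.$$

Otherwise Theorem 3.4 gives $\mathbf E\|S_1(\rho-\sigma)\|_1\le1/4$. Since $X\le m(\rho-\sigma)$, we obtain $\mathbf E\operatorname{tr}(S_1X)_+\le m/4$. Also $\mathbf E\operatorname{tr}(S_1X)_-\le1$ by (3.1). Therefore

$$\mathbf E\,\Gamma(S_2X)\le\mathbf E\,\Gamma(S_1X)\le\sqrt m/2.$$

The claim follows with $\kappa=\sqrt{1-\beta^2/4}$. □

PROOF OF THEOREM 3.1. Let $\Lambda_t=\operatorname{tr}S_t\rho/\operatorname{tr}S_t\sigma$. By Theorem 3.6 and martingale convergence, $\Lambda_t$ has a limit in $]0,\infty[$ $\mathbf P^\sigma$-a.s. Define

$$Z_t=\int_0^\infty\frac{\Gamma(\Lambda_t\rho_t-\lambda\sigma_t)}{(1+\lambda)^2}\,d\lambda=\frac1{\operatorname{tr}S_t\sigma}\int_0^\infty\frac{\Gamma(S_t(\rho-\lambda\sigma))}{(1+\lambda)^2}\,d\lambda.$$

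By Lemma 3.7, $Z$ is a nonnegative $\mathbf P^\sigma$-supermartingale. As $\Gamma(\rho-\lambda\sigma)\le\sqrt\lambda$, we have $\mathbf E^\sigma Z_{2n}\le\frac\pi2\kappa^n$. The maximal inequality gives

$$\mathbf P^\sigma\Big(\sup_{t\ge2n}Z_t>\kappa^{n/2}\Big)\le\frac\pi2\,\kappa^{n/2}.$$

By the Borel–Cantelli lemma, $Z_t=O(\kappa^{t/4})$ a.s.

Now let $\ell=\frac12\|\rho_t-\sigma_t\|_1=\operatorname{tr}(\rho_t-\sigma_t)_\pm\le1$. If $|\nu-1|\le\ell/2$, then $\operatorname{tr}(\rho_t-\nu\sigma_t)_\pm\ge\ell/2$. Restricting the integral to $\lambda=\nu\Lambda_t$ for such $\nu$ yields

$$Z_t\ge\frac{2\Lambda_t^2\,\ell^2}{(2+3\Lambda_t)^2}.$$

The theorem follows with $\gamma=\frac18\log(1/\kappa)$. In case (I), Appendix A gives $\omega(t)=Lt$. □

**4. Proof of Theorem 3.4.** In this section $C$ denotes constants that depend only on $G$ and $A$. We first show that a force acting for a short time can convert any phase space translation into any other.

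LEMMA 4.1. *Let $0<\varepsilon\le1$ and $z,z'\in\mathbb R^{2d}$. There are smooth functions $r,u:[0,\varepsilon]\to\mathbb R^d$ with*

$$\|r\|_\infty\le C(|z|+|z'|),\qquad\|u\|_2^2\le C\varepsilon^{-3}(|z|+|z'|)^2,$$

*such that, with $h_t=\int_0^tu_s\,ds$, every continuous path $f$ satisfies*

$$\Big\|U_\varepsilon[f+h]D(z)-e^{i\int_0^\varepsilon r\cdot df}D(z')U_\varepsilon[f-h]\Big\|\le\omega(\varepsilon)(1+\|r\|_\infty).$$

PROOF. Let $r$ be the cubic polynomial for which $y=(r,G^{-1}\dot r)$ satisfies $y_0=z$ and $y_\varepsilon=z'$. Put $u=\frac12(G^{-1}\ddot r+Ar)$. The bounds on $r$ and $u$ follow by rescaling time, and $y$ is driven by $2h$.

Let $\zeta=(q,k)$ be driven by $f-h$, with $\zeta_0=0$. Then $\zeta+y$ is driven by $f+h$. Lemma 2.2(1) and (2.1) give

$$U_\varepsilon[f+h]D(z)=e^{i\theta}D(\zeta_\varepsilon+z')T_\varepsilon[q+r],\qquad D(z')U_\varepsilon[f-h]=e^{i\theta'}D(\zeta_\varepsilon+z')T_\varepsilon[q],$$

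where

$$\theta=\frac12\int_0^\varepsilon(q+r)\cdot d(f+h),\qquad\theta'=\frac12\int_0^\varepsilon q\cdot d(f-h)+\frac12[y_\varepsilon,\zeta_\varepsilon].$$

Since $A$ and $G$ are symmetric, $d[y,\zeta]=2q\cdot dh-r\cdot d(f-h)$. It follows that $\theta-\theta'=\int_0^\varepsilon r\cdot df$. Now apply Lemma 2.2(2). □

The force $u$ is large when $\varepsilon$ is small, but it does not appear in the error. The next lemma connects forces with the record. It is a form of the formula for the characteristic functional of a continuous measurement [1].

LEMMA 4.2. *Let $u\in L^2([0,t];\mathbb R^d)$ and $h=\int_0^\cdot u_s\,ds$. For $O$ bounded and $X$ trace class,*

$$\mathbf E\Big[e^{i\eta^{-1/2}\int u\cdot dY}\operatorname{tr}(O\,S_tX)\Big]=e^{-\|u\|_2^2/(2\eta)}\,\mathbf E\operatorname{tr}\big(U_t[W-h]^*\,O\,U_t[W+h]\,X\big).$$

PROOF. For square integrable functions $F,F'$ of $W$, we claim that

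$$\mathbf E\big[e^{i\int u\cdot dW}\,\overline{\Phi F'}\,\Phi F\big]=e^{-\|u\|_2^2/2}\,\mathbf E\big[\overline{F'(W-h)}\,F(W+h)\big].\tag{4.1}$$

By the Cameron–Martin theorem, the right side is the inner product of $F'$ with $F(W+2h)\exp(-\int u\cdot dW-\|u\|_2^2)$, and this function has the same norm as $F$. Both sides are therefore bounded sesquilinear forms. It suffices to compare them for $F=\mathcal E(iv)$ and $F'=\mathcal E(iv')$ with $v,v'$ real. In that case both equal

$$\exp\big(\langle v,v'\rangle+i\langle u,v+v'\rangle-\tfrac12\|u\|_2^2\big).$$

For $X=|\psi\rangle\langle\phi|$, apply (4.1) to the coordinates of $F=OU_t[W]\psi$ and $F'=U_t[W]\phi$, and sum. The independent noise $W'$ contributes the further factor $\exp(-(1-\eta)\|u\|_2^2/(2\eta))$. The general case follows by linearity and continuity. □

PROPOSITION 4.3. *Put $\delta(\varepsilon)=C(\omega(\varepsilon)+\sqrt\varepsilon)$. With $u$ as in Lemma 4.1, every trace class $X$ satisfies*

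$$\Big|e^{\|u\|_2^2/(2\eta)}\,\mathbf E\Big[e^{i\eta^{-1/2}\int u\cdot dY}\,\widehat{S_\varepsilon X}(z')\Big]-\hat X(z)\Big|\le\delta(\varepsilon)(1+|z|+|z'|)\|X\|_1.$$

PROOF. Apply Lemma 4.2 with $O=D(z')^*$. By Lemma 4.1,

$$\big\|U_\varepsilon[W-h]^*D(z')^*U_\varepsilon[W+h]-D(z)^*\big\|\le\omega(\varepsilon)(1+\|r\|_\infty)+\Big|\int_0^\varepsilon r\cdot dW\Big|.$$

The last term has expectation at most $\sqrt\varepsilon\,\|r\|_\infty$. □

We use this proposition twice. Taking $z'=0$ reads the state from the future record. Taking $z=0$ locates the state from the past record.

PROOF OF THEOREM 3.4. Put $X=\rho-\sigma$, $\tau=(\rho+\sigma)/2$ and $\beta=\mathbf E|\operatorname{tr}S_2X|$.

*Step 1: observation.* Apply Proposition 4.3 with $z'=0$ on the interval $[1,1+\varepsilon]$, conditionally on $\mathcal F_1$. We have $\mathbf E|\operatorname{tr}S_{1+\varepsilon}X|\le\beta$ and $\mathbf E\|S_1X\|_1\le2$. Hence

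$$\mathbf E|\widehat{S_1X}(z)|\le\alpha(\beta,z):=2\wedge\inf_{0<\varepsilon\le1}\Big\{\beta\,e^{C|z|^2/(\eta\varepsilon^3)}+2\delta(\varepsilon)(1+|z|)\Big\}.$$

For each fixed $z$, $\alpha(\beta,z)\to0$ as $\beta\to0$.

*Step 2: localization.* Apply Proposition 4.3 to the pair $(0,z)$ and the operator $S_{1-\varepsilon}\tau$, on the interval $[1-\varepsilon,1]$. Taking expectations gives

$$\mathbf E^\tau|\hat\tau_1(z)|=\mathbf E|\widehat{S_1\tau}(z)|\ge\varphi(z):=\sup_{0<\varepsilon\le1}e^{-C|z|^2/(\eta\varepsilon^3)}\big(1-\delta(\varepsilon)(1+|z|)\big)_+.$$

The function $\varphi$ does not depend on $\tau$, and $\varphi(z)\to1$ as $z\to0$. Let $\nu_s$ and $m_s$ be as in Appendix B. By Jensen's inequality,

$$\mathbf E^\tau m_s(\tau_1)\ge\mu(s):=\int\varphi(z)^2e^{-|z|^2/4}\,\nu_s(dz),$$

and $\mu(s)\to1$ as $s\to0$.

*Step 3: conclusion.* Apply Lemma B.1 to $S_1\rho/\operatorname{tr}S_1\tau$ and $S_1\sigma/\operatorname{tr}S_1\tau$, and integrate with respect to $\mathbf P^\tau$. Steps 1 and 2 give

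$$\mathbf E\|S_1X\|_1\le\Xi(\beta):=\inf_{s>0}\Big\{6\sqrt{1-\mu(s)}+\int\alpha(\beta,z)g_s(z)\,dz\Big\}.$$

For fixed $s$, the integral tends to zero with $\beta$ by dominated convergence. Letting $s\to0$ afterwards shows that $\Xi(0+)=0$. □

**5. Proof of Theorem 3.6.** We write $\mathbf P^\rho$ as a density relative to a measure that does not depend on $\rho$. Two lemmas will show that this density is almost everywhere positive. Fix $t>0$, and let $(\Omega_t,\mathbf Q_t)$ be Wiener space over $[0,t]$.

LEMMA 5.1. *Let $O$ be a bounded operator from $\mathcal H$ to a Hilbert space, and let $\psi\ne0$. If $OU_t[W]\psi=0$ a.s., then $O=0$.*

PROOF. Fix $z$ and $\varepsilon<\min(t,1)$, and take $h$ from Lemma 4.1 for the pair $(0,z)$. Adding $2h$ to the increments of $W$ on $[t-\varepsilon,t]$ preserves null sets. Thus

$$O\,U_\varepsilon[\vartheta_{t-\varepsilon}W+2h]\,U_{t-\varepsilon}[W]\psi=0\qquad\text{a.s.}$$

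Lemma 4.1, applied with $f=\vartheta_{t-\varepsilon}W+h$, now gives

$$\|OD(z)U_t[W]\psi\|\le\omega(\varepsilon)(1+C|z|)\|O\|\|\psi\|\qquad\text{a.s.}$$

Let $\varepsilon\to0$ along a sequence, and let $z$ range over a countable dense set. We find a path $f$ such that $OD(z)U_t[f]\psi=0$ for all $z$. The vectors $D(z)U_t[f]\psi$ span a dense subspace by irreducibility. □

LEMMA 5.2. *Let $(\Omega',\bar{\mathbf P})$ be a probability space. Suppose that $F\in L^2(\mathbf Q_t\otimes\bar{\mathbf P};\ell^2)$ satisfies $\int\|F(w,y)\|^2\,\bar{\mathbf P}(dy)\le1$ for a.e. $w$, and let $\Phi$ act on the variable $w$. Then, up to a null set, $\{\Phi F=0\}=\Omega_t\times N$ for some measurable $N\subset\Omega'$. Moreover, $F=0$ a.e. on this set.*

PROOF. Choose an orthonormal basis $(e_k)$ of $L^2([0,t];\mathbb R^d)$. We use the independent Gaussian variables $\xi_k=\int e_k\cdot dW$ as coordinates on $\Omega_t$. In these coordinates $\Phi$ is the tensor product of copies of the transform

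$$g\longmapsto\frac{e^{\xi^2/4}}{\sqrt{4\pi}}\int e^{-i\xi s/2}\,e^{-s^2/4}g(s)\,ds,\tag{5.1}$$

as one checks on exponentials.

Fix $k$. Let $g(s,\cdot)$ be the result of transforming $F$ in all coordinates other than $\xi_k=s$. By unitarity, $\|g(s,\cdot)\|_{L^2}\le1$ for a.e. $s$. By Fubini's theorem, for a.e. value of the remaining variables,

$$\int e^{R|s|-s^2/4}\,\|g(s,\cdot)\|_{\ell^2}\,ds<\infty\qquad\text{for all }R\in\mathbb N.$$

For such values, (5.1) shows that $\Phi F$ agrees a.e. with an entire function of $\xi_k$. That function vanishes either identically or only on a null set.

Thus the indicator of $\{\Phi F=0\}$ does not depend on $\xi_k$, up to a null set. This holds for every $k$. Kolmogorov's zero–one law, applied for a.e. fixed $y$, gives the first claim. The second follows from the injectivity of $\Phi$. □

PROOF OF THEOREM 3.6. Assume first that $\eta=1$. Write $\mathbf P^\psi$ for the record law of a unit vector $\psi$, and extend it to all vectors by $\mathbf P^{c\psi}=|c|^2\mathbf P^\psi$. For each event $N$, the map $\psi\mapsto\mathbf P^\psi(N)$ is a bounded nonnegative quadratic form. This is clear on each $\mathcal F_s$, and extends by the monotone class theorem.

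Let $(\phi_j)_{j\ge1}$ be an orthonormal basis of $\mathcal H$, and put $\bar{\mathbf P}=\sum_j2^{-j}\mathbf P^{\phi_j}$. Polarization at $(\phi_j,\phi_k)$ gives complex measures, which are absolutely continuous with respect to $\bar{\mathbf P}$ by the Cauchy–Schwarz inequality. Their densities $M_{jk}(y)$ form a nonnegative definite matrix for a.e. $y$. Cholesky factorization provides measurable vectors $v_j(y)\in\ell^2$ with $\langle v_j(y),v_k(y)\rangle=M_{jk}(y)$. Then $J\phi_j=v_j$ defines an isometry $J:\mathcal H\to L^2(\bar{\mathbf P};\ell^2)$ such that

$$d\mathbf P^\psi=\|J\psi\|_{\ell^2}^2\,d\bar{\mathbf P}\qquad\text{for all }\psi\in\mathcal H.$$

Fix a unit vector $\psi$, and split the record into its restriction to $[0,t]$ and its later increments. By the Markov property, $\mathbf P^\psi$ has density

$$\|J\Psi_t\psi\|_{\ell^2}^2=\|\Phi(JU_t[W]\psi)\|_{\ell^2}^2$$

with respect to $\mathbf Q_t\otimes\bar{\mathbf P}$. Lemma 5.2 applies to $F=JU_t[W]\psi$. The zero set of the density is therefore $\Omega_t\times N$, and $\mathbf 1_NJU_t[W]\psi=0$ a.s. By Lemma 5.1, $\mathbf 1_NJ=0$. Hence

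$$\bar{\mathbf P}(N)=\sum_j2^{-j}\|\mathbf 1_NJ\phi_j\|^2=0.$$

We conclude that $\mathbf P^\psi\sim\mathbf Q_t\otimes\bar{\mathbf P}$ for every unit vector $\psi$. The same holds for mixed states, which are countable mixtures of pure ones. As $t$ was arbitrary, both claims follow for $\eta=1$.

For $\eta<1$, the record law is the image, under $(W,W')\mapsto Y$, of the product of the law just considered with Wiener measure. Equivalence is preserved by products and images. □

## APPENDIX A: CONSTRUCTION OF THE DYNAMICS

We construct the propagators for smooth potentials and then pass to the limit. Write $H_0=\frac12p\cdot Gp+\frac12x\cdot Ax$.

PROOF OF LEMMA 2.2. *Smooth potentials.* Suppose first that $V_1$ is smooth and bounded, with bounded derivatives. Let $T_t[q]$ be the propagator of $H_0+V_1(\cdot+q_t)$. It is given by a Dyson series and preserves the Schwartz space.

For $f\in C^1$ and $\zeta=(q,k)$ driven by $f$, we have on that space

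$$\frac d{dt}D(\zeta_t)=iD(\zeta_t)\big(\dot k\cdot x-\dot q\cdot p-\tfrac12[\zeta,\dot\zeta]\big),\qquad D(\zeta)^*(x,p)D(\zeta)=(x+q,p+k).$$

These identities show that the right side of (1) solves $i\dot U=(H-\dot f\cdot x)U$. So (1) and (3) hold with $U_t[f]$ the propagator of this equation. The right side of (1) is strongly continuous in $f$ for the uniform norm. This defines $U_t[f]$ for continuous $f$, and (1) and (3) persist.

The function $\tilde\phi_t=e^{-if_t\cdot x}U_t[f]\psi$ is a distributional solution of

$$i\partial_t\tilde\phi=\big(\tfrac12(p+f_t)\cdot G(p+f_t)+V\big)\tilde\phi,$$

first for $f\in C^1$ and then for continuous $f$. Taking $f=W$ and applying Itô's formula gives (4).

It now suffices to find smooth potentials $V^n$ of this kind, converging to $V_1$ in $L^2_{\rm loc}$, whose propagators $T^n_t[q]$ converge strongly and satisfy (2) with a common $\omega$. All four properties then pass to the limit.

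*Case (I).* Truncate $V_1$ at $\pm n$ and mollify at scale $1/n$. The resulting $V^n$ satisfy (I) with the same $L$, and converge to $V_1$ a.e. and locally boundedly. Duhamel's formula gives (2) with $\omega(t)=Lt$.

The potential $V$ is locally bounded and bounded below by $-C(1+|x|^2)$. Hence $H$ is essentially self-adjoint on $C_c^\infty$ by the Faris–Lavine theorem [23], Section X.5. It follows that $e^{-it(H_0+V^n)}\to e^{-itH}$ strongly. The multiplication operators $V^n(\cdot+q_t)-V^n$ are uniformly bounded on bounded time intervals and converge strongly. The Dyson series for $T_t^n[q]$ around $H_0+V^n$ therefore converge strongly.

*Case (II).* We follow Yajima [27]. Choose smooth $V_b^n\to V_b$ boundedly a.e., and $v_\alpha^n\in C_c^\infty$ converging to $v_\alpha$ in $L^2$. After a linear change of variables we may take $G=I$. Let $E_\alpha=L^4((\ker\pi_\alpha)^\perp;L^2(\ker\pi_\alpha))$.

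The three-dimensional Strichartz estimate [16], for Hilbert space valued functions, gives

$$\|e^{-isH_0}\psi\|_{L^{8/3}(\mathbb R;E_\alpha)}\le C\|\psi\|.$$

Put $\mathcal Z_t=C([0,t];\mathcal H)\cap\bigcap_\alpha L^{8/3}([0,t];E_\alpha)$. By duality and the Christ–Kiselev lemma [8], the map $F\mapsto\int_0^se^{-i(s-s')H_0}F_{s'}\,ds'$ is bounded into $\mathcal Z_t$ from $L^1([0,t];\mathcal H)$ and from each $L^{8/5}([0,t];E_\alpha^*)$, uniformly in $t$.

By Hölder's inequality, multiplication by $v_\alpha^n(\pi_\alpha(\cdot+q_s))$ maps $L^{8/3}([0,t];E_\alpha)$ to $L^{8/5}([0,t];E_\alpha^*)$ with norm at most $Ct^{1/4}\|v^n_\alpha\|_2$. Thus, for $t\le1$, the Duhamel operator of $V^n(\cdot+q_s)$ has norm at most $Ct^{1/4}$ on $\mathcal Z_t$, uniformly in $n$ and $q$. It also converges strongly as $n\to\infty$.

For $t$ below some $t_0>0$, the Neumann series shows that $T_t^n[q]$ converges strongly and that $\|T_t^n[q]-e^{-itH_0}\|\le Ct^{1/4}$. Convergence for all $t$ follows by composition. Property (2) holds with $\omega(t)=Ct^{1/4}$ after enlarging $C$. □

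LEMMA A.1. *Equation (1.1) has at most one weak solution with a given initial value.*

PROOF. For $u\in\mathbb R^d$, consider $K_u=iH-\frac12|x|^2+u\cdot x$ on $C_c^\infty$. The operator $K_u-\frac12|u|^2$ is dissipative. We claim that $\lambda-K_u$ has dense range for large $\lambda$, so that the closure of $K_u$ generates a semigroup.

If $g$ is orthogonal to the range, then $(\lambda+\frac12|x|^2-u\cdot x+iH)g=0$ in the sense of distributions. Locally, $V$ is $|p|^2$-bounded with relative bound zero, so $g\in H^1_{\rm loc}$. For a real cutoff function $\chi$, put

$$a=\|\chi(1+|x|)g\|,\qquad b=\|\chi\nabla g\|,\qquad c=\|g\nabla\chi\|.$$

Pair the equation with $\chi^2g$. The real part gives $a^2\le Cbc$, and the imaginary part gives $b\le C(a+c)$. Hence $a\le Cc$. Letting $\chi\uparrow1$ with $\|\nabla\chi\|_\infty\to0$ shows that $g=0$.

Now let $\psi_t$ be a weak solution with $\psi_0=0$, and let $u$ be a real step function. By Itô's formula, $m_t=\mathbf E[\mathcal E(u\mathbf 1_{[0,t]})\psi_t]$ satisfies $\frac d{dt}\langle\varphi,m_t\rangle=\langle K_{u_t}\varphi,m_t\rangle$ for $\varphi\in C_c^\infty$. This extends to the domain of the closure. Testing against the semigroup on each interval where $u$ is constant gives $m_t=0$. These exponentials are total, so $\psi_t=0$. □

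## APPENDIX B: CHARACTERISTIC FUNCTIONS AND THE TRACE NORM

Characteristic functions control the trace norm for operators that are localized somewhere in phase space. The following inequality expresses this in a form that does not depend on the location. Let $\nu_s$ be the centered Gaussian law on $\mathbb R^{2d}$ with covariance $sI$. For a state $\tau$, put

$$m_s(\tau)=\int|\hat\tau(z)|^2e^{-|z|^2/4}\,\nu_s(dz).$$

LEMMA B.1. *For each $s>0$ there is a nonnegative $g_s\in L^1(\mathbb R^{2d})$ with the following property. If $\rho,\sigma\ge0$ and $\tau=(\rho+\sigma)/2$ is a state, then*

$$\|\rho-\sigma\|_1\le6\sqrt{1-m_s(\tau)}+\int|\hat\rho(z)-\hat\sigma(z)|\,g_s(z)\,dz.$$

PROOF. Write $O^w=D(w)OD(w)^*$. The operator $R=\int D(z)\,\nu_s(dz)$ is self-adjoint, has norm at most one, and has a Schwartz kernel. Its spectral projection $\Pi$ for $[\frac12,1]$ therefore has finite rank, and the range of $\Pi$ has an orthonormal basis $e_1,\dots,e_n$ of Schwartz functions.

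Let $\varphi_0(x)=\pi^{-d/4}e^{-|x|^2/2}$. The Husimi function $Q(w)=(2\pi)^{-d}\langle D(w)\varphi_0,\tau D(w)\varphi_0\rangle$ is a probability density, and

$$\int e^{i[w,z]}Q(w)\,dw=\hat\tau(z)e^{-|z|^2/4}.$$

By (2.1), $\operatorname{tr}(\tau R^w)=\int e^{i[w,z]}\,\overline{\hat\tau(z)}\,\nu_s(dz)$. Its average against $Q$ is $m_s(\tau)$, so $\operatorname{tr}(\tau R^w)\ge m_s(\tau)$ for some $w$. Since $1-\Pi\le2(1-R)$, we obtain

$$\operatorname{tr}\big(\tau(1-\Pi^w)\big)\le2(1-m_s(\tau)).$$

For a positive trace class operator $B$ and a projection $P$, the Cauchy–Schwarz inequality gives $\|B-PBP\|_1\le2\sqrt{\operatorname{tr}B\cdot\operatorname{tr}(B(1-P))}$. Apply this to $\rho$ and $\sigma$. With $X=\rho-\sigma$, we get

$$\|X-\Pi^wX\Pi^w\|_1\le4\sqrt{\operatorname{tr}(\tau(1-\Pi^w))}\le6\sqrt{1-m_s(\tau)}.$$

Finally, let $E_{jk}=|e_j\rangle\langle e_k|$. The Plancherel formula reads $\operatorname{tr}(XE^*)=(2\pi)^{-d}\int\hat X\,\overline{\hat E}\,dz$, and $|\widehat{E^w}|=|\hat E|$. Hence

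$$\|\Pi^wX\Pi^w\|_1\le\sum_{j,k}|\operatorname{tr}(XE_{jk}^w)|\le\int|\hat X(z)|\,g_s(z)\,dz,\qquad g_s=(2\pi)^{-d}\sum_{j,k}|\hat E_{jk}|.$$

Each $\hat E_{jk}$ is a Schwartz function, so $g_s$ is integrable. It depends only on $s$ and $d$. □
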